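\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\III}{{\mathcal I}}
\newcommand{\BBB}{{\mathcal B}}
\newcommand{\CCC}{{\mathcal C}}
\newcommand{\DDD}{{\mathcal D}}
\newcommand{\EEE}{{\mathcal E}}
\newcommand{\FFF}{{\mathcal F}}
\newcommand{\GGG}{{\mathcal G}}
\newcommand{\LLL}{{\mathcal L}}
\newcommand{\MMM}{{\mathcal M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spl}{\operatorname{Spl}}
\newcommand{\MI}{\operatorname{MI}}
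\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\lra}{\longrightarrow}

\title[Instanton bundles on the cubic threefold]
{The Kodaira dimension of the moduli of instanton bundles on the cubic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The main component of the moduli space of rank 2 instanton bundles of
charge $n$ on a general cubic threefold is shown to be of general type for
every $n\geq 8$. So is the general fiber of its Abel--Jacobi map. The proof
degenerates the cubic to the secant variety of a rational normal quartic.
In the limit one finds bundles on the plane, whose jumping lines tangent to
a fixed conic are lifted to a hyperelliptic curve of genus 5. As a
consequence, moduli components of general type are obtained on the general
member of each of the nine irrational families of Fano threefolds of Picard
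number one.
\end{abstract}
\maketitle

\section*{Introduction}

Since the work of Clemens and Griffiths \cite{CG}, the intermediate Jacobian
$J(X)$ of a smooth cubic threefold $X$ has been studied through families of
curves on $X$. Markushevich and Tikhomirov \cite{MT} asked for the fibers of
the Abel--Jacobi map of such a family. Abel's theorem suggests that they
should become simple in large degree. For elliptic quintics they found
projective spaces, parametrized by stable rank 2 bundles with $c_1=0$,
$c_2=2$. The moduli space of these bundles turned out to be open in $J(X)$
\cite{IM}, \cite{Dru}.

Later results pointed the same way. Harris, Roth and Starr \cite{HRS} found
unirational fibers for curves of low degree, and Voisin \cite{Vo} related
rationally connected fibers to the integral Hodge conjecture. Li, Lin,
Pertusi and Zhao \cite[Theorem 7.10]{LLPZ} obtained Fano fibers of
arbitrarily large dimension from moduli of stable objects in the Kuznetsov
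component of $X$.

The direct continuation of the moduli space of \cite{MT} is the series of
moduli spaces of rank 2 instanton bundles with $c_2=n$, studied by Kuznetsov
\cite{Ku} and Faenzi \cite{Fa}. Starting from the bundles of \cite{MT},
Faenzi constructed for each $n$ a generically smooth component $\MI_n(X)$ of
dimension $4n-3$. We call it the main component. These papers do not
determine its birational type.

We prove that for general $X$ and every $n\geq 8$, {\em the variety
$\MI_n(X)$ and the general fiber of its Abel--Jacobi map are of general
type} (Theorem \ref{main}). Thus the analogy with Abel's theorem fails for
these bundles, and also for the curves on which their sections vanish.
The result passes from the cubic to the other eight irrational families of
Fano threefolds of Picard number one (Theorem \ref{fano}). The bound 8 comes
from our method. We do not treat $3\leq n\leq 7$, special cubics, or
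possible further components.

For comparison, J.~Li \cite{Li} obtained moduli spaces of general type from
surfaces which are themselves of general type, whereas moduli of bundles on
the plane are unirational. That a Fano variety can have moduli spaces of
curves with positive canonical class was observed by Starr \cite{St}; see
also \cite{dJS}. The difficulty in such questions lies in the singularities
of the moduli space. We move it to the plane by means of Collino's
degeneration of the cubic \cite{Co} and the semicontinuity of plurigenera.

The paper is organized as follows.

Section 1 collects the facts we use on instantons, plane sheaves,
discrepancies and specialization.

In Section 2 we construct bundles on the degenerate cubic. They form a
variety $N$, generically finite over the moduli space $M$ of plane sheaves,
and they deform to instantons of the main component.

Section 3 contains two lemmas on jumping lines.

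Section 4 is the technical core. The anticanonical class of $M$ is
represented by the sheaves which jump on one of six given lines. We bound
the singularities of this divisor when the lines are tangent to a conic.

In Section 5 we deduce that $N$ is of general type and prove the main
results.

\section{Background and known results}

We work over $\CC$. Stability means slope stability. A variety is of general
type if a smooth projective model of it is.

\subsection{}\label{inst}
An {\em instanton} of charge $n$ on a smooth cubic threefold $X$ is a stable
rank 2 bundle $\EEE$ with $c_1=0$, $c_2$ of degree $n$, and
$H^1(\EEE(-1))=0$. By Riemann--Roch, $\chi(\EEE)=2-n$. The instantons of
charge 2 form an irreducible variety. Its closure $\MI_2(X)$ in the
Gieseker--Maruyama moduli space contains the sums $\III_l\oplus\III_{l'}$ of
ideal sheaves of lines \cite{Dru}.

For $n>2$, consider the {\em elementary transforms} $\ker(\EEE\to\OOO_l)$,
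where $\EEE\in\MI_{n-1}(X)$ is an instanton, trivial on the line $l$, and
the map is surjective. They form an irreducible family. Its general member
is a smooth point of the moduli space and deforms to an instanton \cite{Fa};
for general $X$ this will be reproved in Proposition \ref{maincomp}. The
component containing this family is $\MI_n(X)$.

The second Chern class in the Chow group defines, up to translation, the
Abel--Jacobi map $\Psi:\MI_n(X)\dashrightarrow J(X)$. It is regular at the
smooth stable points. It is dominant for $n=2$ by \cite{MT}. Hence it is
dominant for all $n$, since an elementary transform has second Chern class
$c_2(\EEE)+[l]$.

\subsection{}\label{plane}
Let $\MMM$ be the stack of semistable torsion free sheaves $G$ on $\PP^2$
of rank 2, with trivialized determinant and $c_2=n$. It is smooth of
dimension $4n-3$. Its stable locus is a $\mu_2$-gerbe over a smooth
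irreducible variety $M$. The other points are extensions of ideal sheaves of
finite subschemes, and have codimension $\geq n-1$.

By the Grauert--M\"ulich theorem, $G$ is trivial on a general line. The lines
on which it is non-trivial, or {\em jumps}, form a curve $\beta(G)$ of degree
$n$ in the dual plane. The {\em Barth map} $\beta$ is a morphism both on
$\MMM$ and on the Gieseker compactification $\overline M$. The general curve
$\beta(G)$ is smooth \cite{Ba}, and $\beta$ is generically injective for
$n\geq4$ \cite{LT}. For $n\geq3$, $\overline M$ is locally factorial and
$\Pic\overline M\simeq\ZZ^2$ \cite{Dre}.

\subsection{}\label{jump}
Let $\CCC$ be the smooth stack of coherent sheaves $F$ of rank 2 and degree
0 on $\PP^1$. The determinant of $R\Gamma(F(-1))$ defines a divisor
$\DDD\subset\CCC$, supported on the sheaves $F\not\simeq\OOO^2$.

Let $Y$ be a smooth rational surface. Consider an open substack of finite
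type in the stack of torsion free rank 2 sheaves $G$ on $Y$ with trivialized
determinant and $\Ext^2(G,G)=0$. It is smooth. Restriction to a smooth
rational curve $\Gamma\subset Y$ maps it to $\CCC$, and this map is smooth
where $\Ext^2(G,G(-\Gamma))=0$. Denote by $D_\Gamma$ the pullback of $\DDD$.
Let $\mu(\Gamma)$ be the direct image of $c_2(\mathbf G)\cdot\Gamma$, where
$\mathbf G$ is the universal sheaf; it is linear in the class of $\Gamma$.
Grothendieck--Riemann--Roch, applied to $\mathbf G|_\Gamma(-1)$ and to
$R{\mathcal H}om(\mathbf G,\mathbf G)$, gives the usual formulas
\begin{equation}\label{grr}
D_\Gamma\sim_\QQ\mu(\Gamma),\qquad K\sim_\QQ\mu(2K_Y),
\end{equation}
where $K$ is the canonical class of the stack (compare \cite[Ch.~8]{HL}).
On the plane, $D_\ell$ is the pullback by $\beta$ of the hyperplane of curves
through the point $\ell$.

\subsection{}\label{adj}
Write $a(E;U,D)$ for the log discrepancy of a divisor $E$ over a pair
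$(U,D)$, and $\mld(Z;U,D)$ for its infimum over the divisors with center in a
closed set $Z$. We use inversion of adjunction \cite[Theorem 1.1]{EM} in the
following iterated form. Let $D_1,\ldots,D_k$ be divisors on a smooth variety
$U$, all of whose partial intersections are normal of the expected
codimension. Put $S=\bigcap D_j$. If $Z\subset S$ is closed and nowhere
dense, then
$$\mld(Z;U,D_1+\cdots+D_k)=\mld(Z;S).$$

\subsection{}\label{taka}
Let a normal variety map projectively, with connected fibers, onto a smooth
curve. By Nakayama \cite[Ch.~VI]{Nak} and Takayama \cite{Ta}, if a component
of some fiber is of general type, then so is the general fiber. We apply
this to the algebraic space $\Spl$ of simple sheaves \cite{AK}.

\begin{lemma}\label{spec}
Let ${\mathcal V}\to B$ be a flat projective family over a smooth curve,
whose fibers $V_t$, $t\neq0$, are smooth with Picard group $\ZZ$. Let
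$N\subset\Spl(V_0)$ be an irreducible open subset of finite type,
consisting of rank 2 bundles $\GGG$ with trivial determinant and
$H^0(\GGG)=\Ext^2(\GGG,\GGG)=0$. Assume that every non-zero map between two
of them is an isomorphism.

If $N$ is of general type, then for general $t$ the deformations of these
bundles to $V_t$ are dense in generically smooth components of the moduli
space of stable bundles, which are of general type and of dimension
$\dim N$.
\end{lemma}

\begin{proof}
The space $\Spl({\mathcal V}/B)$ is smooth over $B$ along $N$. Choose in it
an irreducible open subset $\mathcal N$ of finite type, smooth over $B$,
with central fiber $N$, and consisting of bundles without sections. For
$t\neq0$ these have $c_1=0$, hence are stable.

If two families in $\mathcal N$ over a discrete valuation ring are
generically isomorphic, a multiple of the isomorphism extends to a map which
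is non-zero on the closed fiber. It is then an isomorphism. So $\mathcal N$
is separated. By Chow's lemma it receives a proper birational map from a
quasiprojective variety. This map is an isomorphism over the generic point of
the divisor $N$. Compactify, normalize, take the Stein factorization over
$B$, and apply \ref{taka}.
\end{proof}

\section{Vector bundles from the chordal cubic}

\subsection{}\label{deg}
Let $R\simeq\PP^1$ be the standard rational normal quartic in $\PP^4$. Put
$Q=R\times R$, and let $\pi:Q\to\Sym^2R=\PP^2$ be the quotient map. It sends
$f_u=\{u\}\times R$ isomorphically onto a line $\ell_u$. These lines are the
tangents to the branch conic, and we call them simply {\em tangent lines}.

The secant variety of $R$ is a cubic $\Phi_0=0$ with transversal $A_1$
singularities along $R$. Its blowup along $R$ is a $\PP^1$-bundle
$\sigma:\tilde X\to\PP^2$, whose fibers are the secants. The exceptional
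divisor is $Q$, and $\sigma|_Q=\pi$; see \cite{Co}.

Fix a cubic form $\Phi_1$ with coefficients algebraically independent over
$\QQ$. The zeros $b_1,\ldots,b_{12}$ of $g=\Phi_1|_R$ are then algebraically
independent too. Let $X_t=\{\Phi_0+t^2\Phi_1=0\}$, and blow up
$R\times\{0\}$ in the total space of this family. The new central fiber has
normal crossings:
$$V_0=\tilde X\cup W,\qquad \tilde X\cap W=Q.$$
Here $p:W\to R$ is the bundle of quadric surfaces $q+t^2g=0$, where $q$ is
the non-degenerate quadratic form induced by $\Phi_0$ on the normal bundle of
$R$. The fiber $W_u$ meets $Q$ in the plane section $f_u$. It is smooth,
unless $u$ is one of the $b_j$. The rulings of the fibers are parametrized by
the double cover $C\to R$ branched at the $b_j$, a curve of genus 5.

\subsection{}\label{defN}
Intersecting $\beta(G)$ with the conic of tangent lines, we get a rational map
$$\alpha:M\dashrightarrow\Sym^{2n}R=\PP^{2n}.$$
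The multiplicity of $u$ in $\alpha(G)$ is the length at $u$ of
$R^1p_*(\pi^*G\otimes\OOO_Q(0,-1))$. Let $\kappa:\Sym^{2n}C\to\PP^{2n}$ be
the natural map. Define $N$ as the set of pairs
$(G,z)\in M\times\Sym^{2n}C$ such that
$$\alpha(G)=\kappa(z)=u_1+\cdots+u_{2n},$$
with the $u_i$ distinct from one another and from the $b_j$. It is an \'etale
cover of a dense open subset of $M$. We do not need to know whether it is
connected.

\subsection{}\label{constr}
We attach to $(G,z)\in N$ a sheaf on $V_0$. Since $u_i$ has multiplicity one,
the restriction of $\pi^*G$ to $f_{u_i}$ has a unique quotient $\OOO(-1)$.
Consider the kernel of $\pi^*G\to\bigoplus\OOO_{f_{u_i}}(-1)$. Counting
lengths, we see that its twist by $\OOO_Q(0,-1)$ has $R^1p_*=0$. So the
kernel is trivial on every fiber, and we have
\begin{equation}\label{onQ}
0\lra p^*P\lra\pi^*G\lra\textstyle\bigoplus_i\OOO_{f_{u_i}}(-1)\lra0
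\end{equation}
for a rank 2 bundle $P$ on $R$.

The divisor $z$ selects a ruling of each quadric $W_{u_i}$. Let
$\LLL_i=\OOO(1,0)$ be the corresponding line bundle, and let $P_i$ be the
fiber of $P(u_i)$ at $u_i$. Restriction to $Q$ maps
$\Ext^1_W(\LLL_i^{-1},p^*P)=H^0(\LLL_i)\otimes P_i$ isomorphically onto
$\Ext^1_Q(\OOO_{f_{u_i}}(-1),p^*P)=H^0(\OOO_{f_{u_i}}(1))\otimes P_i$.
So (\ref{onQ}) is the restriction of a unique extension
\begin{equation}\label{onW}
0\lra p^*P\lra G_W\lra\textstyle\bigoplus_i\LLL_i^{-1}\lra0
\end{equation}
on $W$. Put
$$\GGG=\ker(\sigma^*G\oplus G_W\lra\pi^*G).$$
\'Etale locally on $N$, the $u_i$ and the rulings are given by sections, and
the construction yields a flat family of sheaves.

Each of the extensions (\ref{onQ}), (\ref{onW}) is locally free exactly when
all its components, viewed as $2\times2$ matrices, are invertible. So if $G$
is locally free, then $\GGG$ is the vector bundle glued from $\sigma^*G$ and
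$G_W$, and $G_W|_{W_{u_i}}\simeq\LLL_i\oplus\LLL_i^{-1}$. The determinant of
$G_W$ comes from $R$ and is trivial on $Q$. Hence $\det\GGG$ is trivial.

\begin{proposition}\label{glued}
Let $(G,z)\in N$, with $G$ locally free. Then:

a) $H^i(\GGG)=H^i(G)$, $\Ext^i(\GGG,\GGG)=\Ext^i(G,G)$ and $H^i(\GGG(-1))=0$
for all $i$, where $\OOO(1)$ is pulled back from $\PP^4$;

b) a non-zero map between two such bundles is an isomorphism;

c) the locally free part of $N$ is an open subset of $\Spl(V_0)$, and the
small deformations of $\GGG$ to $X_t$ are instantons of charge $n$.
\end{proposition}

\begin{proof}
a) The sheaf $\OOO(-Q)$ has no cohomology on any fiber of $W\to R$, and the
sheaves $\LLL_i^{\pm1}(-Q)$ have none either. By (\ref{onW}),
$$Rp_*G_W(-Q)=0,\qquad R\Hom(G_W,G_W(-Q))=0.$$
Tensor the sequence $0\to\OOO_W(-Q)\to\OOO_{V_0}\to\OOO_{\tilde X}\to0$ by
$\GGG$, by ${\mathcal E}nd\,\GGG$ and by $\GGG(-1)$. As $\OOO_W(1)$ comes
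from $R$, all three groups can be computed on $\tilde X$. It remains to apply
$R\sigma_*$.

b) If the map vanishes on $\tilde X$, it vanishes on $Q$. It then vanishes on
the general $W_u$, where both bundles are trivial, and so everywhere.
Otherwise it is an isomorphism on $\tilde X$, by the stability of the plane
bundles. Then its determinant is a non-zero constant.

c) The bundle $\GGG$ determines $G$ and the rulings. By a), we have an
injective map of smooth spaces of the same dimension, hence an open
embedding. The last assertion follows from a) by semicontinuity, since
$\chi(G)=2-n$.
\end{proof}

\begin{proposition}\label{maincomp}
For every $n\geq2$, the locally free part of $N$ has a component $N_n$ whose
deformations to a general $X_t$ lie in $\MI_n(X_t)$.
\end{proposition}

\begin{proof}
For $n=2$ this follows from \ref{inst}. Let $(G',z')\in N_{n-1}$ give the
bundle $\GGG'$. Take a general point $x=\pi(u,u')$ and a surjection
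$G'\to\OOO_x$ with kernel $G$. Then $\alpha(G)=\alpha(G')+u+u'$. Complete
$z'$ to $z$ by choosing rulings of $W_u$ and $W_{u'}$.

Let $m\subset W_u$ and $m'\subset W_{u'}$ be the lines of these rulings
through $(u,u')$ and $(u',u)$. Put $\lambda=m\cup\sigma^{-1}(x)\cup m'$.
This chain of rational curves crosses $Q$ transversely, so it is a local
complete intersection in $V_0$. Its normal bundle and $\GGG'|_\lambda$ are
trivial on each component, hence trivial.

Over a neighborhood of $u\in R$ we have
$\pi^*G=\OOO\oplus\III_{(u,u')}$. The sequence
$$0\lra\OOO_W(-W_u)\lra\III_m\lra\OOO_{W_u}(-m)\lra0$$
shows that $G_W=\OOO\oplus\III_m$ there. The same holds over $u'$. Hence
$\GGG=\ker(\GGG'\to\OOO_\lambda)$. This sheaf is perfect, with derived
restrictions $\sigma^*G$ and $G_W$. The proof of Proposition \ref{glued}, a)
therefore applies: $\GGG$ is simple, and $\Ext^2(\GGG,\GGG)=0$.

An analytic neighborhood of $[\GGG]$ in the relative moduli space is thus the
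product of a ball with the $t$-disc. The bundle $\GGG'$ deforms into
$\MI_{n-1}(X_t)$, the curve $\lambda$ deforms to a line, and the surjection
deforms with them. So the ball over $t\neq0$ contains an elementary
transform as in \ref{inst}, and therefore lies in $\MI_n(X_t)$. The ball over
$0$ contains the locally free points of $N$ near $(G,z)$. Take for $N_n$ their
component.
\end{proof}

\section{Jumping divisors}

From now on $n\geq8$. Let $\widehat\DDD$ be the stack of exact sequences
$$0\lra F'\lra F\lra F''\lra0$$
on $\PP^1$, where $F'$ and $F''$ have rank 1 and degrees $1$ and $-1$.
Torsion is allowed. The forgetful map $\nu:\widehat\DDD\to\CCC$ is a relative
Quot scheme, so it is proper.

\begin{lemma}\label{line}
a) $\DDD$ is normal, $\nu$ is a resolution of $\DDD$, and
$K_{\widehat\DDD}-\nu^*K_\DDD$ is effective.

b) The cokernel of the differential of $\widehat\DDD\to\CCC$ is
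$\Ext^1(F',F'')$.

c) At a point of codimension $c\leq2$ in $\widehat\DDD$, the fiber of $\nu$
has dimension $\leq c$.
\end{lemma}

\begin{proof}
The sheaves with torsion of length $t$ and locally free part
$\OOO(a)\oplus\OOO(b)$, $a\geq b$, have codimension $2t+\max(a-b-1,0)$ in
$\CCC$. So the points of codimension $\leq1$ in $\DDD$ are
$\OOO(1)\oplus\OOO(-1)$ and $\OOO\oplus\OOO(-1)\oplus\OOO_x$. In both cases
$h^0(F(-1))=1$. The differential of the equation of $\DDD$ is then the map
$$\Ext^1(F,F)\lra\Hom\bigl(H^0(F(-1)),H^1(F(-1))\bigr),$$
which is non-zero. Hence $\DDD$ is normal.

The map from $\widehat\DDD$ to the stack of pairs $(F',F'')$ is smooth with
irreducible fibers. So $\widehat\DDD$ is smooth, and the locus where $F',F''$
have torsion of lengths $t',t''$ is irreducible of codimension $t'+t''$. The
open stratum maps isomorphically onto the stratum of
$\OOO(1)\oplus\OOO(-1)$. The general points of the two strata of codimension
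1 map to $\OOO\oplus\OOO(-1)\oplus\OOO_x$ and $\OOO(2)\oplus\OOO(-2)$. At the
first, $\DDD$ is smooth. At the second, it is the quadric cone
$x_0x_2=x_1^2$ in $H^1(\OOO(-4))$, a canonical singularity. This proves a).

Assertion b) is standard, and the tangent space to the fiber is
$\Hom(F',F'')$. Here $F'$ and $F''$ are sums of their torsion with
$\OOO(1-t')$ and $\OOO(-1-t'')$. Inspection gives
$\dim\Hom(F',F'')\leq t'+t''$ for $t'+t''\leq2$, whence c).
\end{proof}

Let $D_{\rm disc}\subset M$ be the zero scheme of the discriminant of the
binary form defining $\alpha(G)$.

\begin{lemma}\label{disc}
$D_{\rm disc}$ is a reduced divisor.
\end{lemma}

\begin{proof}
We first show that $\beta(G)$ is reduced outside codimension 2. Take a stable
bundle $G'$ with $c_2=n-1$ and $\beta(G')$ smooth. The kernels of the
surjections $G'\to\OOO_x$ form a complete threefold $\PP(G')\subset M$. Their
curves of jumping lines are unions of $\beta(G')$ with a line, hence reduced.
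The determinant line bundle attached to a class of rank $r$ and degree $d$ on
$\PP^2$ restricts to $\PP(G')$ as $\pm(r\xi+dH)$, where $\xi$ is the
tautological class and $H$ the class of a line. So
$\Pic\overline M\simeq\ZZ^2$ injects into $\Pic\PP(G')$. Therefore every prime
divisor of $\overline M$ meets $\PP(G')$, which proves the claim.

Let $M'\subset M$ be the open set where $\beta(G)$ is smooth. A prime divisor
in $M\setminus M'$ is $PGL_3$-invariant, and a general translate of a reduced
curve is transversal to a given conic. So no such divisor lies in
$D_{\rm disc}$.

Finally, pull $D_{\rm disc}$ back by the smooth map $PGL_3\times M'\to M'$.
On $PGL_3\times\{G\}$ we get the discriminant of the intersection of a moving
smooth conic with the smooth curve $\beta(G)$. By reflexivity of the Veronese
image of $\beta(G)$, a general tangent conic has just one, simple, tangency.
There the discriminant vanishes to order one.
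\end{proof}

\section{Six tangent lines}

\subsection{}\label{six}
Write $\ell_j$ for the tangent line at $b_j$. Fix a subset
$I\subset\{1,\ldots,12\}$ of six elements. Let $Y$ be the blowup of $\PP^2$
at the 15 points $\ell_i\cap\ell_j$, $i,j\in I$, with exceptional curves
$e_{ij}$. Let $H$ be the class of a line and $\Gamma_j$ the proper transform
of $\ell_j$. We abbreviate both $D_{\ell_j}$ and $D_{\Gamma_j}$ to $D_j$. The
six curves $\Gamma_j$, $j\in I$, are disjoint, and
\begin{equation}\label{coble}
\textstyle\sum_{j\in I}\Gamma_j\sim-2K_Y.
\end{equation}
Let $s$ be the equation of this divisor. The double cover
$\tilde Y\to Y$ given by $\sqrt s$ is a K3 surface.

The class $H_0=2H-K_Y=2H+\frac12\sum_{j\in I}\Gamma_j$ is nef and big. The
only curves orthogonal to it are the $\Gamma_j$, $j\in I$, and
$H_0\cdot K_Y=0$. So $H_\epsilon=H_0+\epsilon H$ is ample for $\epsilon>0$.
Walls are locally finite in the positive cone \cite[4.C]{HL}. We can
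therefore fix $\epsilon$ so small that every $H_\epsilon$-semistable sheaf of
rank 2 with $c_1=0$, $c_2=n$ is $H_0$-semistable.

Let $\MMM_I$ be the stack of $H_\epsilon$-semistable torsion free sheaves of
this type, with trivialized determinant. It is of finite type, and
$\Ext^2(G,G)=0$ on it because $K_Y\cdot H_\epsilon<0$. The pullback of a
general $G\in M$ lies in $\MMM_I$, since it is trivial on a general line and
on each $\Gamma_j$. Let $U\to\MMM_I$ be a smooth chart by a variety of
dimension $d$. We take all charts to be defined over the algebraic closure
$k_I$ of $\QQ(b_j:j\in I)$.

Denote by $\BBB$ the locus, in $U$ or in $M$, of sheaves which jump on the
general tangent line.

\begin{lemma}\label{base}
$\BBB$ has codimension $\geq n+1$, both in $U$ and in $M$.
\end{lemma}

\begin{proof}
We start with a general computation. Let $0\to A\to G\to A'\to0$ be an
extension of torsion free rank 1 sheaves on a smooth rational surface, with
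$c_1(A)=L=-c_1(A')$. Assume that
\begin{equation}\label{van}
h^0(-L)=h^0(K-2L)=h^0(K+L)=0 .
\end{equation}
Then $\Ext^2(A,A)$, $\Ext^2(A',A')$ and $\Ext^2(A',A)$ vanish, so
$\Ext^1(G,G)\to\Ext^1(A,A')$ is surjective. Moreover, $\chi(-L)\leq0$, and
Riemann--Roch gives
\begin{equation}\label{rr}
\dim\Ext^1(A,A')\geq-\chi(A,A')=c_2(G)+1-2\chi(-L)\geq c_2(G)+1.
\end{equation}
A first order deformation of $G$ to which $A$ extends has zero image in
$\Ext^1(A,A')$.

Now let $G$ be a general point of a component $Z$ of $\BBB\subset U$. The
subsheaves $A$ below are canonical. So they extend to flat families over an
open subset of $Z$.

Suppose first that $G$ jumps on the general line of the plane. By
Grauert--M\"ulich, it has a unique saturated rank 1 subsheaf $A$ with
$L\cdot H>0$. We have $(K_Y+L)\cdot H_\epsilon<0$, so (\ref{van}) holds. Then
(\ref{rr}) bounds the codimension of $Z$.

Suppose now that $G$ is trivial on the general line. Let
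$\pi:\tilde Q=Q\times_{\PP^2}Y\to Y$ be the induced double cover; $\tilde Q$
is a blowup of $Q$. Let $f$ be a general fiber of $\tilde Q\to R$, and
$A\subset\pi^*G$ the saturated subsheaf which gives the positive summand on
$f$. Then $L\cdot f>0$. Also $L\cdot\pi^*H\leq0$, because $\pi^*G$ is trivial
on the preimage of a general line. So (\ref{van}) holds. Hence
$\Lambda=\Ext^1(A,A')$ has dimension $\geq2n+1$, and it is a quotient of
$$\Ext^1(\pi^*G,\pi^*G)=\pi^*\Ext^1(G,G)\oplus\delta\cdot\pi^*\Ext^1(G,G(-H)).$$
Here $\delta=x_0y_1-x_1y_0$ in bihomogeneous coordinates on $Q$. Let
$\Lambda_0\subset\Lambda$ be the image of the first summand. The codimension
of $Z$ is at least $\dim\Lambda_0$.

The forms $h_0=x_0y_0$ and $h_1=x_0y_1+x_1y_0$ come from $\PP^2$, and
$$x_0\delta=x_0h_1-2x_1h_0 .$$
It follows that $x_0\Lambda\subset x_0\Lambda_0+x_1\Lambda_0$ inside
$\Ext^1(A,A'(f))$. Choose the coordinates so that $f=\{x_0=0\}$. Then
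multiplication by $x_0$ is injective on $\Lambda$, since $\Hom(A,A'|_f)=0$.
Thus $2\dim\Lambda_0\geq2n+1$, as required.

For $M$ only the second case occurs, and the same proof applies with
$\tilde Q=Q$.
\end{proof}

For $I_0\subset I$, restriction to the curves $\Gamma_j$, $j\in I_0$, defines
a map $\rho:U\to\CCC^{I_0}$. Its critical points come from the K3 cover, like
the singular points of moduli spaces on Enriques surfaces \cite{Kim}.

\begin{lemma}\label{crit}
If $I_0\neq I$, then $\rho$ is smooth. If $I_0=I$, the cokernel of $d\rho$ is
an invertible sheaf on a closed subscheme $\Sigma\subset U$, whose Zariski
tangent spaces have dimension $\leq d-2n+3$.
\end{lemma}

\begin{proof}
The cokernel at $G$ is $\Ext^2(G,G(-\sum_{I_0}\Gamma_j))$. By Serre duality
and (\ref{coble}), its dual is the space of maps $\phi:G\to G(-K_Y)$ which
vanish on the $\Gamma_j$, $j\in I\setminus I_0$.

An effective divisor of $H_0$-degree $\leq0$ has the form
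$\sum_I m_j\Gamma_j$. Its degrees $m_i+m_j$ on the $e_{ij}$ cannot all be
odd, so it is not congruent to $K_Y$ modulo 2. In particular,
$H^0(-K_Y)=0$ and $H^0(-2K_Y)=\CC s$. Thus $\phi$ has trace zero, and
$\phi^2=cs$ for a constant $c$.

Suppose that $\phi\neq0$ and $c=0$. Then $A=\ker\phi$ has rank 1, and $\phi$
induces a non-zero map $G/A\to A(-K_Y)$. So $2c_1(A)-K_Y$ is effective. Its
$H_0$-degree is $\leq0$ by semistability, which is impossible. Hence $c\neq0$
for every $\phi\neq0$. It follows that $\phi$ vanishes on no $\Gamma_j$. Since
$c$ is a quadratic form in $\phi$, it also follows that $\phi$ is unique up
to a scalar. This proves everything except the last estimate.

At a point of $\Sigma$, normalize $\phi$ by $\phi^2=s$. It makes $G$ the
direct image of a torsion free rank 1 sheaf $\FFF$ on $\tilde Y$. By
Bogomolov's inequality,
$$\operatorname{length}(\FFF^{**}/\FFF)=\operatorname{length}(G^{**}/G)
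=n-c_2(G^{**})\leq n.$$
So $\dim\Ext^1(\FFF,\FFF)\leq2n$. Over a tangent vector to $\Sigma$, the
cokernel of $d\rho$ is free of rank 1. By duality, $\phi$ extends to the
corresponding first order deformation of $G$. The extension is again
traceless, and after rescaling its square is $s$. So the deformation comes
from $\Ext^1(\FFF,\FFF)$. Since $T_GU$ maps onto $\Ext^1(G,G)$, which has
dimension $\geq4n-3$, the estimate follows.
\end{proof}

Put $S=\bigcap_{j\in I_0}D_j\subset U$ and
$\widehat S=U\times_{\CCC^{I_0}}\widehat\DDD^{I_0}$. Denote the projection
$\widehat S\to S$ again by $\nu$.

\begin{proposition}\label{terminal}
The following assertions hold for every $I_0\subset I$.

(i) $S$ is normal of codimension $|I_0|$, and $\nu$ is proper and birational.

(ii) $\widehat S$ has terminal Gorenstein singularities, and
$K_{\widehat S}-\nu^*K_S$ is effective.

(iii) $\nu^{-1}(\BBB)$ has codimension $\geq2$ in $\widehat S$.
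\end{proposition}

\begin{proof}
Where $\rho$ is smooth, (i) and (ii) follow from Lemma \ref{line}, a). By
Lemma \ref{line}, c), the image of a prime divisor of $\widehat S$ has there
codimension at most $|I_0|+2\leq8$ in $U$. Since $n+1>8$, Lemma \ref{base}
gives (iii).

It remains to take $I_0=I$ and to work near $\Sigma$, which has codimension
$\geq13$. Serre's criterion shows that $S$ is a normal complete intersection.
As $d\rho$ has corank 1, we can extend $\rho$, \'etale locally, to a smooth
map $U\times{\mathbb A}^1\to\CCC^I$. Then $\widehat S$ is the zero scheme of
the coordinate $h$ of ${\mathbb A}^1$ on the smooth variety
$$S^+=(U\times{\mathbb A}^1)\times_{\CCC^I}\widehat\DDD^I,\qquad\dim S^+=d-5.$$
By Lemma \ref{line}, c), a subvariety of $\widehat S$ of codimension $\leq2$
in $S^+$ has image of dimension $\geq d-9$. It cannot lie over $\Sigma$. So
$\widehat S$ is a hypersurface, in which $\nu^{-1}(\Sigma)$ has codimension
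$\geq2$. Hence it is normal, and all the assertions except terminality follow
from the first case.

At a singular point of $\widehat S$, the kernel of the Hessian of $h$ is the
tangent space to the scheme $\Xi=\{h=dh=0\}$. By Lemma \ref{line}, b),
$\OOO_\Xi$ is the cokernel, on $\widehat S$, of
$$T_U\lra\textstyle\bigoplus_{j\in I}\Ext^1(F'_j,F''_j).$$
This is a quotient of the cokernel of $d\rho$, so $\Xi$ maps to $\Sigma$.

We claim that this map is injective on tangent vectors. A vector in the
kernel leaves $G$ constant and deforms each $F'_j$ to a subsheaf
$F'_{j,\varepsilon}$ of $G|_{\Gamma_j}\otimes\CC[\varepsilon]$. Over
$\CC[\varepsilon]$ both cokernels are free of rank 1, so they coincide.
Dually, $\phi_j=\phi|_{\Gamma_j}$ factors through a map
$F''_{j,\varepsilon}\to F'_{j,\varepsilon}(-2)$. Up to a twist, this says
$$\operatorname{im}\phi_j\subset F'_{j,\varepsilon}\subset\ker\phi_j .$$
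But $\phi$ is injective on $G$ and $\phi^2=s$, so the outer terms are equal.
Hence $F'_{j,\varepsilon}$ is constant, as claimed.

By Lemma \ref{crit}, the Hessian has rank at least
$(d-5)-(d-2n+3)=2n-8$. A hypersurface whose singular points are all double
points of rank $\geq4$ is terminal, and the proof is complete.
\end{proof}

\begin{corollary}\label{lc}
Let $E$ be a divisor over $U$, whose center lies in $m$ of the $D_j$ with
$j\notin I$. Then
$$a\bigl(E;U,\textstyle\sum_{j\in I}D_j\bigr)\geq\min(m,2).$$
\end{corollary}

\begin{proof}
Let $Z$ be the center, and $I_0=\{j\in I:Z\subset D_j\}$. A sheaf outside
$\BBB$ jumps on only finitely many tangent lines. Hence a subvariety not
lying over $\BBB$ is not contained in $D_j$, if $b_j$ is transcendental over
its field of definition. Now $\widehat S$ is defined over $k_I$, and the
$b_j$, $j\notin I$, are algebraically independent over $k_I$. By Proposition
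\ref{terminal}, (iii), one such $D_j$ cuts out a subset of codimension
$\geq1$ on $\widehat S$, and two of them a subset of codimension $\geq2$.

If $Z$ is a component of $S$, then $m=0$. The $D_j$, $j\in I_0$, are
transversal at its generic point, so the log discrepancy is $\geq0$.
Otherwise, by \ref{adj} and Proposition \ref{terminal}, the log discrepancy
is at least
$$\mld(Z;S)\geq\mld(\nu^{-1}Z;\widehat S).$$
The last number is $\geq1$, and it is $\geq2$ when $\nu^{-1}Z$ has
codimension $\geq2$.
\end{proof}

\section{Kodaira dimension and the fibers of the Abel--Jacobi map}

\subsection{}\label{AE}
Let $E$ be a prime divisor on a smooth variety birational to $M$. The fraction
field of the strict henselization at $E$ has trivial Brauer group, so the
generic sheaf is defined over it. By Langton's theorem \cite{La}, this sheaf
has a semistable reduction, without base change. Thus, on an \'etale
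neighborhood $T$ of the generic point of $E$, we get a generically \'etale map
$\gamma:T\to\MMM$. Fix one, and put
$$A(E)=1+\ord_E(\operatorname{Jac}\gamma),\qquad d_j(E)=\ord_E\gamma^*D_j .$$
The positive integer $A(E)$ is at least the codimension of $\gamma(E)$. If
$\gamma(E)$ meets the stable locus, it is the log discrepancy of $E$ over $M$.

\begin{lemma}\label{ineq}
For every $I$ of six elements,
$$A(E)-\sum_{j\in I}d_j(E)\geq\min\bigl(2,\ \#\{j\notin I:d_j(E)>0\}\bigr).$$
\end{lemma}

\begin{proof}
Let $\MMM'\subset\MMM$ consist of the sheaves which are locally free at the
15 blown up points. The other sheaves have torsion on some $\ell_j$.
Restriction to a line is smooth on $\MMM$, so they have codimension $\geq2$.

Pullback makes $\MMM'$ an open substack of the stack of sheaves on $Y$. Let
$\MMM^+$ be the component of $\MMM'\cup\MMM_I$ containing it. By (\ref{grr})
and (\ref{coble}), there is a rational $r$-canonical form $\omega$ on
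$\MMM^+$ with divisor $-r\sum_ID_j$. As $\MMM'$ contains all points of
codimension 1 of $\MMM$, the divisor of $\omega$ on $\MMM$ is given by the
same formula.

Apply Langton's theorem on $Y$. After shrinking $T$, we get a second map
$\gamma_I:T\to\MMM_I$, generically equal to $\gamma$. For a suitable chart
$U$, the map $T\times_{\MMM_I}U\to U$ is generically \'etale, and a component
of the preimage of $E$ lies over a divisor $E_I$ over $U$, with ramification
index $e\geq1$. Computing the order of $\omega$ in the two ways, we find
$$A(E)-\sum_{j\in I}d_j(E)=1+\frac1r\ord_E\omega
=e\cdot a\bigl(E_I;U,\textstyle\sum_{j\in I}D_j\bigr).$$

Let $j\notin I$, and choose a general line $\ell$, so that
$\gamma(E)\not\subset D_\ell$. By (\ref{grr}), a multiple of $D_j-D_\ell$ is
the divisor of one and the same rational function on $\MMM^+$ and on $\MMM$.
Comparing its orders along $E$ gives $\ord_E\gamma_I^*D_j\geq d_j(E)$. So the
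center of $E_I$ lies in $D_j$ whenever $d_j(E)>0$. Apply Corollary \ref{lc}.
\end{proof}

Now we use all twelve lines. Put
$$a(E)=A(E)-\frac12\sum_{j=1}^{12}d_j(E).$$

\begin{proposition}\label{list}
We have $a(E)\geq\frac32$, except in the following cases:

(i) $E$ is a component of some $D_j\subset M$, and $a(E)=\frac12$;

(ii) $E$ is any other prime divisor on $M$, and $a(E)=1$;

(iii) $E$ is obtained by blowing up a component of some
$D_i\cap D_j\subset M$, and $a(E)=1$.

In cases (i) and (iii), the center of $E$ is not contained in $D_{\rm disc}$.
\end{proposition}

\begin{proof}
By Lemma \ref{base} and the genericity argument of Corollary \ref{lc}, any
two or three of the divisors $D_{\rm disc},D_1,\ldots,D_{12}$ on $M$ meet
properly. This gives the last assertion.

For a partition of the twelve indices into two sets of six, $2a(E)$ is the
sum of the two left hand sides in Lemma \ref{ineq}. If at least three of the
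$d_j(E)$ are positive, place one of these indices in the first set and two in
the second. We obtain $2a(E)\geq3$.

Otherwise, place all indices with $d_j(E)>0$ in the first set. We obtain
$2a(E)\geq A(E)$. So we may assume $A(E)\leq2$. By \ref{plane}, $E$ then has a
center on $M$. It is either a divisor on $M$ or the exceptional divisor of
the blowup of a subvariety of codimension 2. The $D_j$ are normal by
Lemma \ref{line}, so $d_j(E)\leq1$ in both cases. The list follows.
\end{proof}

\begin{theorem}\label{Ngen}
For $n\geq8$, every component of $N$ is of general type.
\end{theorem}

\begin{proof}
Let $\Delta\subset\Sym^{2n}C$ be the divisor of those $z$ which contain a
fiber of $C\to R$. Denote by $x$ the ample class of the divisors through a
given point, and by $\theta$ the pullback of the theta class. The hyperplane
of $\PP^{2n}$ defined by $b_j$ pulls back under $\kappa$ to twice a divisor of
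class $x$. The ramification divisor of $\kappa$ is the sum of these twelve
divisors and $\Delta$. The canonical class of $\Sym^{2n}C$ is
$\theta+(4-2n)x$ \cite[Ch.~VII]{ACGH}, so Hurwitz's formula gives
$$\Delta\equiv\theta+(4-2n)x+2(2n+1)x-12x=\theta+(2n-6)x .$$
Hence $\Delta$ is ample. Note also that the pullback of the discriminant
hypersurface of $\PP^{2n}$ contains $2\Delta$.

Let $\tilde N$ be a smooth projective model of a component of $N$, on which
$\beta$ and the projection $\zeta$ to $\Sym^{2n}C$ are morphisms. Since
$\alpha$ is $\beta$ followed by a linear projection,
\begin{equation}\label{fixed}
\beta^*\OOO(1)\simeq\zeta^*\kappa^*\OOO(1)\otimes\OOO(Z),
\end{equation}
where $Z$ is an effective divisor along which every tangent line is a point
of the curve $\beta$.

By (\ref{grr}), there is a rational $2r$-canonical form on $\MMM$ with divisor
$-r\sum_{j=1}^{12}D_j$. Pull it back to $\tilde N$. A prime divisor
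$E'\subset\tilde N$ lies over a divisor $E$ as in \ref{AE}, with some
ramification index $e$, and we get
$$K_{\tilde N}\sim_\QQ\sum_{E'}c(E')E',\qquad c(E')=e\cdot a(E)-1 .$$

In case (i) of Proposition \ref{list}, $e$ is even, because $D_j$ is reduced
and its hyperplane becomes divisible by 2 on $\Sym^{2n}C$. So all the $c(E')$
are non-negative.

We claim that $c(E')>0$ on the support of $Z+\zeta^*\Delta$. If
$E'\subset Z$, all twelve $d_j(E)$ are positive, so $a(E)\geq\frac32$. Suppose
that $\zeta(E')\subset\Delta$ and $a(E)<\frac32$. Then the center of $E$ lies
in $D_{\rm disc}$, and we are in case (ii). By Lemma \ref{disc}, the
discriminant has order 1 along $E$. It has order $\geq2$ along $E'$. Hence
$e\geq2$, and the claim is proved.

Take $m$ so large that $\OOO(m\Delta)\otimes\kappa^*\OOO(-1)$ is generated by
global sections. By (\ref{fixed}), $Z+m\zeta^*\Delta$ is then linearly
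equivalent to $\beta^*\OOO(1)$ plus an effective divisor. So it is big, as
$\beta$ is generically finite. By the claim, a positive multiple of it is
bounded above by $\sum c(E')E'$. Therefore $K_{\tilde N}$ is big.
\end{proof}

\begin{theorem}\label{main}
Let $n\geq8$, and let $X$ be a general cubic threefold. Then:

(i) $\MI_n(X)$ is of general type.

(ii) Every component of the general fiber of the Abel--Jacobi map
$\Psi:\MI_n(X)\dashrightarrow J(X)$ is of general type and of dimension
$4n-8$.

(iii) For $k\gg0$, the zero loci of general sections of $\EEE(k)$, with
$\EEE$ general in $\MI_n(X)$, are dense in a component of the Hilbert scheme
of smooth curves of degree $3k^2+n$ on $X$. Every component of the general
fiber of its Abel--Jacobi map dominates a variety of general type of
dimension $4n-8$.
\end{theorem}

\begin{proof}
(i) By Proposition \ref{glued} and Theorem \ref{Ngen}, Lemma \ref{spec}
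applies to the component $N_n$ of Proposition \ref{maincomp}. So
$\MI_n(X_t)$ is of general type for general $t$. For very general $t$, the
coefficients of $X_t$ are algebraically independent over $\QQ$. The assertion
therefore holds at the geometric generic point of the space of cubics, and so
on a dense open subset.

(ii) On a smooth projective model, $\Psi$ is a surjective morphism by
\ref{inst}. The canonical class is big, and so is its restriction to a
general fiber.

(iii) Let $\Gamma$ be such a zero locus, and choose $k$ so that $\EEE(k)$ is
generated by global sections and
$H^1(\EEE(k))=H^1(\EEE(-k))=H^2(\EEE(-k))=0$. The sequences
$$0\lra\EEE(-k)\lra\EEE\otimes\EEE\lra\III_\Gamma\otimes\EEE(k)\lra0,$$
$$0\lra\III_\Gamma\otimes\EEE(k)\lra\EEE(k)\lra{\mathcal N}_{\Gamma/X}\lra0$$
give $h^0({\mathcal N}_{\Gamma/X})=h^0(\EEE(k))-1+(4n-3)$. The curve $\Gamma$
is connected, so by Serre's construction it determines $\EEE$, and the section
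up to a scalar. Our family thus has dimension
$h^0({\mathcal N}_{\Gamma/X})$ and is dense in a component. Its Abel--Jacobi
map factors through $\Psi$, and we apply (ii).
\end{proof}

There are nine families of Fano threefolds of Picard number one whose general
member is irrational \cite{IP}. They are the families of index 2 with
$(-K)^3=8,16,24$, and those of index 1 with $(-K)^3=2,4,6,8,10,14$. Each of
the eight families other than the cubics has a degeneration birational to a
general cubic. This allows us to use Lemma \ref{spec} once more.

\begin{theorem}\label{fano}
Let $n\geq8$, and let $V$ be a general member of one of these nine families.
The moduli space of stable rank 2 bundles on $V$ with $c_1=0$ and
$-K_V\cdot c_2=2n$ has a generically smooth component of dimension $4n-3$
which is of general type. If $V$ has index 2, the general point of this
component is an instanton, that is, $H^1(\EEE(-1))=0$.
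\end{theorem}

\begin{proof}
Let $X$ be a general cubic, and let $\tau:X'\to X$ be the blowup of a general
center of the following type.
\begin{center}
\begin{tabular}{l|c|c}
center & index & $(-K_{X'})^3$\\ \hline
one point & 2 & 16\\
two points & 2 & 8\\
conic & 1 & 14\\
twisted cubic & 1 & 10\\
line and conic & 1 & 8\\
rational quartic & 1 & 6\\
elliptic quintic & 1 & 4\\
rational quintic & 1 & 2
\end{tabular}
\end{center}
In each case $-K_{X'}$ is nef and defines a small contraction
$\psi:X'\to V_0$ onto a threefold of Picard number one. For the five connected
curves this is \cite[Theorem A]{BL}. For one point, $\psi$ contracts the six
lines through it.

For two points, the only base point of $|-\frac12K_{X'}|$ is the third point of
$X$ on the line joining them. A contracted curve misses this point, so it lies
in a reducible plane section through the three points. There are finitely
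many such sections, as each contains a line through one of the points. The
lines through the first and the second point give two independent contracted
classes.

For a line $l$ and a conic $c$, write $-K_{X'}=(H-E_l)+(H-E_c)$, with $H$ the
hyperplane class. The first summand is free. The base curve of the second is
the line residual to $c$, on which $-K_{X'}$ has degree 0. Any other curve of
degree 0 lies in a plane through $l$. Such a plane meets the plane of $c$
transversely in one point, so the curve is one of the finitely many lines
meeting both $l$ and $c$. Again there are two independent contracted classes.

Thus $V_0$ is a Fano threefold with terminal Gorenstein singularities. It has
a smoothing \cite{Nam}, with the same degree, index and Picard number
\cite{JR}.

For general $\EEE\in\MI_n(X)$, the bundle $\tau^*\EEE$ is trivial on the
finitely many rational curves contracted by $\psi$. Indeed, choose lines
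missing their images in $X$. An extension of the ideal sheaves of two such
lines is trivial on these curves, which settles charge 2 by \ref{inst}.
Elementary transforms along such lines settle the higher charges. A bundle on
a resolution of a klt variety which is numerically flat on the fibers is a
pullback \cite{GKPT}. So $\tau^*\EEE=\psi^*\EEE_0$, where
$\EEE_0=\psi_*\tau^*\EEE$ is locally free.

Both $\tau^*$ and $\psi^*$ preserve cohomology and $\Ext$ groups of vector
bundles. Hence $\EEE\mapsto\EEE_0$ embeds an open subset of $\MI_n(X)$ as an
open subset of $\Spl(V_0)$, and the hypotheses of Lemma \ref{spec} hold. By
Theorem \ref{main}, the general fiber of the smoothing carries the required
component. A second application of Lemma \ref{spec}, along a very general
curve through this fiber in the parameter space, gives it on the general $V$.

Finally, $-K_{X'}\cdot\tau^*c_2(\EEE)=2n$. In the two cases of index 2 we have
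$R\tau_*\OOO(\frac12K_{X'})=\OOO_X(-1)$. So $H^1(\EEE_0(-1))=0$, and this
persists under deformation.
\end{proof}

\end{document}
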